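\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{notations}{Notations and conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\supp}{supp}
\newcommand{\At}{\mathrm{At}}
\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\Hilb}{\mathrm{K3}^{[n]}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
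\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\bs}{\bar{\sigma}}

\title{Deformation types of Fourier--Mukai partners of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth projective variety which is derived equivalent to a hyperk\"ahler manifold of generalized Kummer, OG6, OG10 or $\Hilb$ type is deformation equivalent to it. Thus no new deformation type arises as a Fourier--Mukai partner of a known one.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n\geq4$, and let $Y$ be a smooth projective variety with an equivalence
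\begin{align*}
\Phi\colon D^b(X)\to D^b(Y).
\end{align*}
Huybrechts and Nieper-Wisskirchen proved that $Y$ is hyperk\"ahler \cite{HN11}, and Taelman proved that $X$ and $Y$ have isomorphic rational Hodge structures \cite{Tae23}. It is an open question whether $X$ and $Y$ are deformation equivalent; see \cite{Bec23,MSY,Yan}. If both are of known deformation type, their second Betti numbers settle it. The difficulty is that $Y$ could be of a new type, since the theorems above determine neither its Beauville--Bogomolov lattice nor its Fujiki constant. We answer the question whenever $X$ is of known type.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $X$ be a projective hyperk\"ahler manifold of type $\Kum_n$, $\mathrm{OG6}$, $\mathrm{OG10}$ or $\Hilb$. Then every smooth projective variety derived equivalent to $X$ is deformation equivalent to $X$.
\end{thm}

Equivalences between two manifolds of the same known type have been studied in \cite{Bec23,MSYZ25,MSY} for $\Hilb$, in \cite{Yan,DWZ} for $\Kum_n$, and in \cite{HS} for OG10. The recent preprint \cite{B2} characterizes the type $\Hilb$ by the equality $b_2=23$ when $n\geq10$, which gives that case of Theorem \ref{thm:intro}. We know of no earlier result of this kind for the other three types, and we do not use \cite{B2}.

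Deformations of Fourier--Mukai kernels were constructed in \cite{Tod09} to first order, in \cite{HMS09} for K3 surfaces, and in \cite{Mor} for Calabi--Yau manifolds. As in \cite{HMS09}, we deform the kernel to non-projective manifolds, which carry few sheaves. We also deform a gerbe, and a very general gerbe forces all supports to be isotropic. A kernel of rank zero then becomes the graph of an isomorphism or a transform along the fibers of a Lagrangian fibration. A kernel of nonzero rank sends line bundles on the fibers of a Lagrangian fibration of $X$ to line bundles on the fibers of one of $Y$. Hence the two dual fibrations have bimeromorphic total spaces. This is a converse to the construction of kernels from two transverse fibrations in \cite{HS}. By a theorem of Kim \cite{Kim}, the dual of a known fibration is a finite quotient of a manifold of the same type. We conclude by lifting to that manifold, using that $Y$ is simply connected.

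\begin{notations}
We work over $\bC$. Hyperk\"ahler manifolds are compact, irreducible, of dimension $2n\geq4$, and not necessarily projective. We write $(-,-)$ for the Beauville--Bogomolov form and $\dv f$ for the divisibility of a class $f$. The symplectic form $\sigma$ is scaled so that $(\sigma,\bs)=1$; thus $x^{0,2}=(x,\sigma)\bs$ for $x\in H^2$. We freely use Huybrechts' projectivity criterion, the deformation equivalence of bimeromorphic hyperk\"ahler manifolds \cite{Huy99}, and Verbitsky's Torelli theorem in the form given in \cite{Mar11}. For a complex $\cQ$ on a product, $\cQ|_y$ is its derived restriction to the slice over $y$.
\end{notations}

\section{Twisted complexes and Lagrangian fibrations}
This section contains three lemmas on arbitrary hyperk\"ahler manifolds, followed by the facts on the known types that we need.

\subsection{Twisted complexes}
Let $\omega$ be a $\bar\partial$-closed $(0,2)$-form on a complex manifold. It defines an $\cO^*$-gerbe through the exponential sequence. An \emph{$\omega$-twisted complex} is a bounded complex of sheaves twisted by this gerbe, with coherent cohomology. Wherever $\omega$ is $\bar\partial$-exact, a primitive identifies twisted complexes with ordinary ones.

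A graded $C^\infty$ vector bundle with a $\bar\partial$-superconnection $\bA$ of degree one such that $\frac{i}{2\pi}\bA^2=\omega$ defines an $\omega$-twisted complex, by the untwisted case \cite{Blo10,BSW23} applied locally. In particular, a $C^\infty$ line bundle $L$ on a compact K\"ahler manifold has an $\omega$-twisted structure if and only if $c_1(L)^{0,2}=[\omega]$. The gerbe comes with a $C^\infty$ trivialization. So twisted complexes have topological Chern characters and Mukai vectors $v=\ch\sqrt{\mathrm{td}}$, which obey the Riemann--Roch theorem for embeddings and the index theorem for families.

On a hyperk\"ahler manifold we take $\omega\in\bC\bs$. Twisted sheaves on a Lagrangian submanifold are then ordinary sheaves. We call $E$ \emph{point-like} if $\Hom(E,E)=\bC$ and $\Ext^{<0}(E,E)=0$. Such a complex has connected support.

\begin{lem}\label{lem:iso}
Let $X$ be hyperk\"ahler. For all but countably many $\omega\in\bC\bs$, the support of every $\omega$-twisted complex is isotropic, and so has dimension at most $n$. It is finite if $\NS(X)=0$. It lies in finitely many fibers if $X$ has a Lagrangian fibration and Picard number one.
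\end{lem}
\begin{proof}
Let $Z$ be a component of the support, of codimension $c$, and let $\nu\colon\widetilde Z\to X$ be a K\"ahler resolution of $Z$. Some cohomology sheaf pulls back to a sheaf of rank $r>0$. Taking its determinant gives $r\nu^*\omega=x^{0,2}$ with $x\in H^2(\widetilde Z,\bZ)$. Hence
\begin{align*}
r\,\omega\cup[Z]=(\nu_*x)^{c,c+2}.
\end{align*}
If $Z$ is not isotropic, then $\int_Z\sigma\bs\kappa^{\dim Z-2}>0$ for a K\"ahler class $\kappa$, so $\bs\cup[Z]\neq0$. The equation then determines $\omega$ from $r$ and two integral classes on $X$. This leaves countably many values.

If $Z$ is isotropic, the kernel of $\nu^*$ on $H^2(X,\bC)$ is defined over $\bQ$ and contains $\sigma$. So it contains $\NS(X)^\perp$. This space contains a K\"ahler class in the first case, and the pullback of an ample class from the base in the second.
\end{proof}

\subsection{Lagrangian fibrations}
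By results of Matsushita \cite{Mat00,Mat16}, a surjective morphism from a hyperk\"ahler manifold to a projective $n$-fold is equidimensional, and its Stein factorization is a Lagrangian fibration. The smooth fibers are abelian varieties with trivial normal bundle, and the restriction of $H^2$ to them has rank one.

\begin{lem}\label{lem:general}
Let $Y$ be hyperk\"ahler, let $f\in\NS(Y)$ be primitive and isotropic, and let the period of $Y$ be very general in $f^\perp$. Assume that $Y$ has algebraic dimension at least $n$. Then a multiple of $f$ defines a Lagrangian fibration $\rho\colon Y\to B'$ over a normal projective variety with $\Cl(B')\cong\bZ$. Every meromorphic map from $Y$ to a projective variety factors through $\rho$, and no proper closed analytic subset of $Y$ dominates $B'$.
\end{lem}
\begin{proof}
The first part is as in \cite{COP10}. We have $\Pic Y=\bZ f$, so after a change of sign $f$ has Iitaka dimension at least $n$. It has degree zero on every curve and lies in the closure of the positive cone, so it is nef. Its numerical dimension is $n$. A nef line bundle whose Iitaka and numerical dimensions agree is semiample on a compact K\"ahler manifold with trivial canonical bundle \cite{Fuj11}. This gives $\rho$. Maps to projective spaces are given by sections of multiples of $f$, so they factor through $\rho$. As $\rho$ is equidimensional, pullback embeds $\Cl(B')$ in $\Pic Y$.

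Let $Z\subsetneq Y$ be irreducible of dimension $d$, and put $p(x)=\int_Zx^d$ for $x\in H^2(Y,\bC)$. The class $[Z]$ stays Hodge for all nearby periods $\sigma_t\in f^\perp$. So $p$ is annihilated by the operators $\sigma_t\wedge\bs_t\in\mathfrak{so}(H^2)$. They span $\wedge^2f^\perp$, the Lie algebra of the stabilizer of $f$. Hence $p$ is a polynomial in $(x,x)$ and $(x,f)$, and $p(x+\tau f)$ has degree at most $d/2<n$ in $\tau$. If $Z$ dominated $B'$, the coefficient of $\tau^n$ would be positive for a K\"ahler class $x$.
\end{proof}

We recall some results on semihomogeneous bundles on an abelian variety $A$ from \cite{Muk78} and \cite[Section 4]{Orl02}. The slope of such a bundle is $c_1/\rank\in\NS(A)_\bQ$. Each is an iterated extension of simple ones of the same slope. The simple ones of a given slope form one orbit of $\Pic^0A$, with finite stabilizers, and all $\Ext$ groups between two non-isomorphic ones vanish.

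\begin{lem}\label{lem:point}
Let $A$ be a smooth fiber of a Lagrangian fibration on a hyperk\"ahler manifold $X$, and let $L\in H^2(X,\bQ)$ restrict to a polarization of $A$. Let $E$ be a point-like twisted complex supported on $A$, with $v(E)\in\bC^*e^{rL}[A]$. Assume that $E$ has a complete family of deformations in which the members supported on $A$ form a locus of dimension at most $n$. Then $E$ is a shift of a simple semihomogeneous bundle on $A$ of slope $rL|_A$.
\end{lem}
\begin{proof}
On the preimage of a small ball in the base, the twist is trivial. There, elements of $H^0(T_A)$ extend to vertical vector fields, and elements of $H^1(\cO_A)$ extend to classes in $H^1(\cO)$. Translating and tensoring $E$ by their exponentials gives a family of complexes supported on $A$ with $2n$ parameters. By the assumption, $E$ is unchanged along a germ of dimension at least $n$.

Filter the cohomology sheaves of $E$ by powers of the ideal of $A$, and let $F_j$ be the graded pieces. Their common stabilizer $H\subset A\times\Pic^0A$ has dimension at least $n$. Some $F_j$ has positive rank, by the form of $v(E)$. Taking its determinant shows that $H\cap\Pic^0A$ is finite, so $H$ surjects onto $A$. Thus all $F_j$ are semihomogeneous bundles, and they have the same slope $\delta$, which is determined by $H$.

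Distinct simple factors remain orthogonal on $X$, because the normal bundle of $A$ is trivial. As $E$ is indecomposable, only one simple factor $V$ occurs. The top cohomology sheaf of $E$ surjects onto $V$, and $V$ embeds in the bottom one. Since $E$ is point-like, the resulting nonzero element of $\Ext^{\leq0}(E,E)$ is an isomorphism. Hence $E$ is a shift of $V$. Pairing $v(E)$ with powers of $L$ gives $\delta^kL^{n-k}=r^kL^n$ on $A$, and $\delta=rL|_A$ by the Hodge index theorem.
\end{proof}

Put $B=\bP^n$. Let $\pi\colon X\to B$ be a Lagrangian fibration with class $f=\pi^*c_1(\cO(1))$. A local $1$-form on $B$ gives a vertical vector field by means of $\sigma$. Regluing $X$ by the flows of multiples of the cocycle $d\log(z_i/z_j)$ gives the \emph{twists} $X^s\to B$, $s\in\bC$. They form a family of hyperk\"ahler manifolds. The form $\sigma$ glues to a form $\sigma_s$, and we scale $s$ so that its class is $\sigma+sf$ \cite{Mar14,Aba,SV}.

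\subsection{The known deformation types}
Let $X$ be of one of the four types, and let $\Aut^\circ(X)$ be the group of automorphisms acting trivially on $H^2$.

\begin{enumerate}
\item[(F1)] The lattice $H^2(X,\bZ)$ contains three orthogonal hyperbolic planes. The monodromy group has finite index in its orthogonal group and contains the Eichler transvections. For OG6 and OG10, primitive isotropic classes have divisibility one \cite{Mar11,Mar23,MR21,MO22}.

\item[(F2)] A primitive isotropic class of $\NS(X)$ in the closure of the birational K\"ahler cone is the class of a Lagrangian fibration over $\bP^n$ on a bimeromorphic model \cite{Mat17,MR21,MO22}. If the class generates $\NS(X)$, this model is $X$ itself.

\item[(F3)] Let $X\to B$ be a Lagrangian fibration with class $f$, and let $K\subset\Aut^\circ(X)$ be the subgroup acting trivially on $B$. Suppose $\dv f=1$. Then $K$ is $(\bZ/(n+1))^2$ for $\Kum_n$, is $(\bZ/2)^4$ for OG6, and is trivial otherwise. An integral class $L$ with $(L,f)=1$ restricts to the primitive polarization $\theta$ of a smooth fiber $A$, and $K$ acts on $A$ as the kernel of $\phi_\theta\colon A\to\Pic^0A$. Nontrivial elements of $K$ have fixed loci of codimension at least four. For $\Kum_n$ with $\dv f>1$, the group $K$ has no element of order $n+1$ \cite{Kim,Wie18}.

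\item[(F4)] Let $\Gamma=\Aut^\circ(X)$ for OG6, and let $\Gamma$ be the first factor of $\Aut^\circ(X)=(\bZ/(n+1))^4\rtimes\{\pm1\}$ for $\Kum_n$. An element of $\Gamma$ which fixes a hyperplane of $B$ pointwise acts trivially on $B$.
\end{enumerate}

To see (F4), deform the fibration to one given by sheaves on the curves of a linear system $|C|$ on an abelian surface \cite{Wie18,MR21}. There $\Gamma$ acts on $|C|$ through translations of the surface \cite{Kim,MW17}. In the Heisenberg representation $H^0(\cO(C))$, a nonzero translation has at least two eigenspaces, all of the same dimension. Since $n+1\geq3$, none is a hyperplane.

\begin{lem}\label{lem:section}
Let $X\to B$ be a Lagrangian fibration of known type with $\dv f=1$. Then some twist of $X$ is projective and has a rational section.
\end{lem}
\begin{proof}
Let $C$ be a curve on a K3 or abelian surface of Picard number one. We take $C$ primitive for $\Hilb$ and $\Kum_n$, and twice a class of square two for OG10 and OG6. The moduli space of sheaves with Mukai vector $v(\cO_C)$ gives a fibration $Z\to|C|$ of the required type, after taking an Albanese fiber and resolving where necessary. Its class has divisibility one, and $C\mapsto\cO_C$ is a section. Let $\ell\in H^2(Z,\bQ)$ be dual to a line in the section.

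By (F1) and Eichler's criterion, a parallel transport from $Z$ to $X$ identifies the classes of the two fibrations. As $(\ell,f)=1$, one twist of $X$ has period orthogonal to $\ell$, and it is projective. By (F2), the periods of such marked fibrations fill a connected component $\Omega$ of the period domain of $\langle f,\ell\rangle^\perp$. Two with the same period are birational over $B$, by the Torelli theorem.

Over a small ball in $\Omega$ these fibrations form a projective family \cite{Mat16}. In it, the locus with a rational section is a countable union of closed analytic subsets, by properness of Hilbert schemes. So this locus is the whole ball once it contains an open set. It contains a neighborhood of the period of $Z$, since the Lagrangian section deforms wherever $\ell$ stays Hodge \cite{Voi92}. Hence it is all of $\Omega$.
\end{proof}

\section{Twisted deformations of kernels}
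From now on $X$ is projective of known type and $\Phi\colon D^b(X)\to D^b(Y)$ is an equivalence with kernel $\cP$. We deform $\cP$ in all directions in which both sides remain manifolds with a gerbe.

\subsection{The extended Mukai lattice}
Put $\tH(X)=\bQ\alpha\oplus H^2(X,\bQ)\oplus\bQ\beta$, where $\alpha,\beta$ are isotropic, orthogonal to $H^2$, and $(\alpha,\beta)=-1$. The Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}(\tH(X))$ acts on $H^*(X,\bQ)$. Cup product with $\lambda\in H^2$ corresponds to the operator $\alpha\mapsto\lambda$, $x\mapsto(\lambda,x)\beta$, $\beta\mapsto0$, whose exponential we write as $e^\lambda$.

The subring generated by $H^2$ embeds equivariantly in $\operatorname{Sym}^n\tH(X)$, and an isotropic vector $w$ determines a line $\langle w^n\rangle$ in it. Thus $\langle\beta^n\rangle$ is spanned by the class of a point, and $\langle(e^\lambda\alpha)^n\rangle$ by $e^\lambda$. If $f\in H^2$ is isotropic and $(L,f)=1$, then $\langle(f+r\beta)^n\rangle$ is spanned by $e^{rL}f^n$.

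By \cite[Theorems A and B, Section 4]{Tae23} there is a Hodge similitude $\varphi\colon\tH(X)\to\tH(Y)$ with the following properties. The cohomological transform $\Phi^H$ is equivariant for the induced isomorphism of Lie algebras, and it sends $\langle w^n\rangle$ to $\langle\varphi(w)^n\rangle$. Put $\gamma=\varphi^{-1}(\beta)$. The rank of $\cP$ is nonzero exactly when $(\beta,\gamma)\neq0$.

Let $D$ be the germ at $[\sigma_X]$ of the quadric
\begin{align*}
\{[w]\in\bP(\tH(X)_\bC):(w,w)=(w,\beta)=(w,\gamma)=0\}.
\end{align*}
It is smooth. A point $t=[w]$ of $D$ determines small deformations $X_t,Y_t$ and $(0,2)$-classes $\omega^X_t,\omega^Y_t$ on them by
\begin{align*}
[w]=[e^{\omega^X_t}\sigma_{X_t}],\qquad[\varphi(w)]=[e^{\omega^Y_t}\sigma_{Y_t}].
\end{align*}

\subsection{Existence of the deformation}
The next proof includes an analytic, twisted form of the semiregularity theorem of \cite{BF03,Pri24}.

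\begin{prop}\label{prop:deform}
For $t\in D$ near the origin, $\cP$ deforms to an $(\omega^Y_t-\omega^X_t)$-twisted complex $\cP_t$ on $W_t=X_t\times Y_t$. It defines an equivalence $\Phi_t$ from $\omega^X_t$-twisted to $\omega^Y_t$-twisted complexes, and
\begin{align}\label{eq:type}
\ch(\cP_t)\,e^{\omega^X_t-\omega^Y_t}\in\bigoplus_{p\geq q}H^{p,q}(W_t).
\end{align}
\end{prop}
\begin{proof}
We first prove \eqref{eq:type} for the class $\ch(\cP)$. The grading of $H^*(X_t,\bC)$ by $p-q$ comes from an element of $\mathfrak{so}(\tH(X)_\bC)$, and the associated decreasing filtration depends only on the isotropic line $\bC\sigma_{X_t}$. The similitude $e^{-\omega^Y_t}\varphi e^{\omega^X_t}$ sends this line to $\bC\sigma_{Y_t}$. So $e^{-\omega^Y_t}\Phi^He^{\omega^X_t}$ respects the filtrations. This is \eqref{eq:type}, because the Todd class is Hodge on $W_t$.

Next, the semiregularity map
\begin{align*}
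\tau\colon\Ext^2(\cP,\cP)\to\bigoplus_pH^{p,p+2}(W_0),\qquad x\mapsto\str(x\exp\At(\cP))
\end{align*}
is injective. Indeed, its Serre dual sends a polyvector class of degree $4n-2$ to its contraction with $\exp\At(\cP)$. On classes pulled back from $X$, this contraction is the isomorphism $\mathrm{HH}^*(X)\cong\Ext^*(\cP,\cP)$, up to signs; see \cite[Lemma 5.8]{Tod09} and \cite[Section 3.2]{Mor}. So the dual is surjective. The same isomorphism gives $\Ext^1(\cP,\cP)=0$.

Represent $\cP$ by a complex $E$ of hermitian vector bundles. Let $d$ be the differential of the Dolbeault complex of $\End E$, and $d^*$ its adjoint. Trivialize the family $W_t$ so that its $\bar\partial$-operators depend holomorphically on $t$. Choose closed $2$-forms $\eta_t$, holomorphic in $t$ and with $\eta_0=0$, whose $(0,2)$-parts on $W_t$ represent $\omega^Y_t-\omega^X_t$. Suitable combinations of $\bs_X$ and $\bs_Y$ will do. The differential of $E$ and the Chern connections give a $\bar\partial$-superconnection $\bA^0_t$ on $W_t$. Put
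\begin{align*}
\bA_t=\bA^0_t+a_t,\qquad F_t=\tfrac{i}{2\pi}\bA_t^2-\eta_t^{0,2}.
\end{align*}
Since $\Ext^1(\cP,\cP)=0$, the implicit function theorem gives a unique small $a_t$ of degree one with $d^*a_t=0$ and $d^*F_t=0$. It is holomorphic in $t$, and smooth by elliptic regularity.

We claim that $F_t=0$ near the origin. Otherwise take $t_j\to0$ with $F_{t_j}\neq0$. The equation $d^*F_t=0$ and the Bianchi identity $[\bA_t,F_t]=0$ form an elliptic system. So a subsequence of $F_{t_j}/\|F_{t_j}\|$ converges smoothly to a nonzero harmonic element $x\in\Ext^2(\cP,\cP)$.

Let $\nabla'_t$ be the $(1,0)$-part on $W_t$ of the Chern connection. The closed form
\begin{align*}
\str\exp\left(\tfrac{i}{2\pi}(\bA_t+\nabla'_t)^2-\eta_t\right)
\end{align*}
represents $\ch(\cP)e^{-\eta_t}$. Give weight $q-p+k$ to a $(p,q)$-form with values in $\End^kE$. The exponent is the sum of $F_t$ in weight $2$, a term $R_t$ of weight $0$, and a term of weight $-2$. Here $R_0$ is a nonzero constant times the Atiyah cocycle. The sum of the $(p,p+2)$-components of the form is therefore
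\begin{align*}
\str(F_t\exp R_t)+O(\|F_t\|^2).
\end{align*}
By \eqref{eq:type}, it integrates to zero against every harmonic form on $W_t$. Dividing by $\|F_{t_j}\|$ and passing to the limit gives $\tau(x)=0$, a contradiction.

Thus the $\bA_t$ define a twisted complex on the total space over $D$. We finish as in \cite[Theorem 4.1]{Mor}. The cones of the unit and counit for the relative adjoint kernel have supports which are proper over $D$ and miss the central fiber. So they vanish near the origin.
\end{proof}

The following lemma lets us make a class of prescribed kind algebraic.

\begin{lem}\label{lem:dense}
Let $N\subset\NS(X)_\bQ$ be a subspace of dimension less than $h^{1,1}(X)$. Let $G\subset O(H^2(X,\bZ))$ have finite index, and let $0\neq x\in H^2(X,\bZ)$. Then arbitrarily near $\sigma_X$ there are periods orthogonal to $N$ and to $gx$ for some $g\in G$.
\end{lem}
\begin{proof}
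Choose an isotropic $e_0\in H^{1,1}(X,\bR)$ outside $N_\bR$. On the germ of periods orthogonal to $N$, the equation $(e_0,-)=0$ holds at $\sigma_X$ with nonzero differential. So it suffices to make the line $\bR gx$ close to $\bR e_0$. Take an integral isotropic $e$ with $\bR e$ close to $\bR e_0$ and $(e,x)\neq0$. Take an integral $a\in e^\perp$ with $(a,a)\neq0$. For sufficiently divisible $k$, the transvection
\begin{align*}
x\mapsto x+k(e,x)a-k(a,x)e-\tfrac{k^2}{2}(a,a)(e,x)e
\end{align*}
belongs to $G$, and the line spanned by the image of $x$ tends to $\bR e$.
\end{proof}

\section{Fourier transforms along the fibers}
Let $X^0\to B$ be a projective Lagrangian fibration of known type with $\dv f=1$ and a rational section. Let $K,L,\theta$ be as in (F3). The group $K$ commutes with the vertical flows, so it acts on all twists $X^s$. We construct transforms between the twists which exchange the twisting parameter with the gerbe, as in the duality of Donagi and Pantev \cite{DP08}. We need not know their behavior on singular fibers.

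\subsection{The Poincar\'e bundle}
Let $U\subset B$ be a dense open set with trivial tangent bundle, over which $X^0$ is smooth and the section is regular. The section is Lagrangian, since $B$ has no holomorphic $2$-forms. So $X^0|_U$ is a symplectic quotient of $T^*U$ by a family of lattices. The closure in $(X^0)^3$ of the graph of addition is invariant under the flows of triples $(\xi,\xi',\xi+\xi')$ of local $1$-forms. It therefore reglues to a closed analytic subset of $X^s\times X^u\times X^{s+u}$.

Let $G^{s,u}$ be a K\"ahler resolution of this subset which equals $X^s\times_UX^u$ over $U$. On it we have $\sigma_{s+u}=\sigma_s+\sigma_u$. Write $L_s$ for the $C^\infty$ line bundle of class $L$ on $X^s$, and put
\begin{align*}
\cL=L_{s+u}\otimes L_s^{-1}\otimes L_u^{-1}.
\end{align*}
Since $c_1(L_s)^{0,2}=((L,\sigma_0)+s)\bs_s$, we obtain
\begin{align}\label{eq:poincare}
c_1(\cL)^{0,2}=u\bs_s+s\bs_u.
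\end{align}
We give $\cL$ the corresponding twisted holomorphic structure. Over a point of $U$, after a choice of origins, it is the pullback of the Poincar\'e bundle by $1\times\phi_\theta$, up to line bundles of degree zero from the factors.

Consequently, the kernel $\cL$ on $G^{s,-u}$ defines a functor $S$ from $u\bs_s$-twisted complexes on $X^s$ to $s\bs_{-u}$-twisted complexes on $X^{-u}$. Let $T$ be the tensor product with $L_s$. Every word in $S$ and $T^{\pm1}$ can be applied to any twisted complex on any twist, and also to a family of such complexes.

\subsection{A criterion for deformation equivalence}

\begin{prop}\label{prop:criterion}
Let $Z\to B$ be a Lagrangian fibration of known type with $\dv f=1$. Let $Y$ be hyperk\"ahler with a surjective morphism $\rho\colon Y\to B$. Let $\cQ$ be a twisted complex on $Z\times Y$ and $r\in\bQ$. Assume that for general $y$ the complex $\cQ|_y$ is a shift of a simple semihomogeneous bundle $V_y$ of slope $r\theta$ on the fiber over $\rho(y)$. Assume also one of the following on a general fiber of $\rho$:
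\begin{enumerate}
\item[(a)] the map $y\mapsto V_y$ is injective;
\item[(b)] the $V_y$ are line bundles and the map $y\mapsto V_y$ is finite of degree $|K|$.
\end{enumerate}
Then $Y$ is deformation equivalent to $Z$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:section}, $Z$ is a twist of some $X^0$ as above. On semihomogeneous bundles on a fiber $A$ over $U$, the functors $T$ and $S$ change $r$ to $r+1$ and $-1/r$. The Euclidean algorithm gives a word which brings $r$ to $0$. One more $S$ gives a word $F$ such that $F(V)$ has finite support for every simple $V$ of slope $r\theta$.

This support is a single $K$-orbit. Indeed, $S(V)$ is the pullback of a simple sheaf by the $K$-cover $\phi_\theta$, up to shift. So it is a direct sum of simple semihomogeneous sheaves which lie in one $K$-orbit. Moreover $T$ commutes with $K$, and $S$ takes isomorphic values on $K$-translates. The claim follows by induction on the length of the word.

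We obtain a map $g\colon M\to A/K$, where $M$ is the $n$-dimensional torus of simple bundles of slope $r\theta$. Let $(a,a')\in A\times A$ act on sheaves by $V\mapsto t_a^*V\otimes\phi_\theta(a')$. This action is transitive on $M$, and $S$ and $T$ intertwine it through matrices in $\mathrm{SL}_2(\bZ)$. So $g$ is equivariant for a homomorphism $A\times A\to A/K$ given by $(a,a')\mapsto ka+k'a'$ with $k,k'$ coprime. Its kernel has dimension $n$ and has $|K|$ components. The stabilizer of a point of $M$ is an $n$-dimensional subgroup of this kernel, so $\deg g\leq|K|$. For line bundles, $g$ is the identification of $M\cong\Pic^0A$ with $A/K$.

The support of $F(\cQ)$ therefore defines a dominant meromorphic map
\begin{align*}
h\colon Y\dashrightarrow X^v/K
\end{align*}
over $B$, for some $v\in\bC$. In both cases $\deg h\leq|K|$.

A component of the fixed locus of a nontrivial element of $K$ is symplectic, of dimension $2d\leq2n-4$. Functions from $B$ Poisson commute on it, so its image has dimension at most $d\leq n-2$. As $\rho$ is equidimensional, there is an open subset of $Y$ with complement of codimension at least two on which $h$ is holomorphic and avoids the branch locus of $X^v\to X^v/K$. This subset is simply connected, so $h$ lifts to a meromorphic map $Y\dashrightarrow X^v$. The lift has degree $\deg h/|K|\leq1$, and hence is bimeromorphic.
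\end{proof}

\section{Kernels of nonzero rank}
This section proves the main case of the theorem.

\begin{prop}\label{prop:nonzero}
If $\rank\cP\neq0$, then $Y$ is deformation equivalent to $X$.
\end{prop}

\subsection{Choice of the deformation}
Write $c_1(\cP)/\rank\cP=\lambda+\mu$ with $\lambda\in H^2(X,\bQ)$ and $\mu\in H^2(Y,\bQ)$. The similitude $\psi=e^{-\mu}\varphi e^{-\lambda}$ exchanges the lines $\bQ\alpha$ and $\bQ\beta$, so it maps $H^2(X,\bQ)$ onto $H^2(Y,\bQ)$. Then $D$ is the whole deformation space of $X$, the period of $Y_t$ is $\psi(\sigma_{X_t})$, and
\begin{align*}
\omega^X_t=-\lambda^{0,2},\qquad\omega^Y_t=\mu^{0,2}.
\end{align*}

The three hyperbolic planes of (F1) contain a primitive totally isotropic sublattice of rank three. In it choose a primitive $f_0$ with $(f_0,\lambda)=(\psi f_0,\mu)=0$. Then $\dv f_0=1$. For all $g$ in a congruence subgroup of $O(H^2(X,\bZ))$, the classes $g\lambda-\lambda$ and $\psi g\psi^{-1}\mu-\mu$ are integral. By Lemma \ref{lem:dense}, we may choose such a $g$ so that $f=gf_0$ is of type $(1,1)$ on some $X_t$ for which $\cP_t$ exists. Tensor $\cP_t$ with twisted line bundles of these two integral classes, and change $\lambda,\mu,\varphi$ accordingly. This preserves $\psi$ and \eqref{eq:type}, and now
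\begin{align}\label{eq:normal}
(f,\lambda)=(\psi f,\mu)=0,\qquad\varphi(f)=\psi(f).
\end{align}

Take $t$ very general in $f^\perp$, and drop it from the notation. Then $\NS(X)=\bZ f$, and after a change of sign $f$ is nef. By (F2) and Lemma \ref{lem:section}, we have $X=X^s$ for some $X^0$ as in Section 4. By \eqref{eq:normal},
\begin{align*}
\omega^X=u\bs_s,\qquad\text{where }u=-(\lambda,\sigma_0)\text{ does not depend on }s.
\end{align*}
The twist $X^u$ is projective. Indeed, if $h$ is ample on $X^0$, then $h+(h,f)\lambda$ is a rational $(1,1)$-class on $X^u$ which pairs nontrivially with $f$. Moving $s$ slightly, we may assume that Lemma \ref{lem:iso} applies to $s\bs_u$ on $X^u$, while $t$ remains very general.

For $\xi\in X^u|_U$, let $M_\xi$ be the restriction of $\cL$ to the fiber of $G^{s,u}\to X^u$ over $\xi$. It is a line bundle of degree zero on a smooth fiber of $X$, and we view it as an $\omega^X$-twisted sheaf on $X$. The family $M_\xi$ is complete. Two members are isomorphic if their parameters lie in one $K$-orbit, and are orthogonal otherwise. Let $\cQ$ be the direct image of $\cL\otimes\cP$ under $G^{s,u}\times Y\to X^u\times Y$. Then
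\begin{align*}
\cQ|_\xi=\Phi(M_\xi)\qquad\text{for }\xi\in X^u|_U.
\end{align*}
By \eqref{eq:poincare}, the complexes $\cQ|_y$ are $s\bs_u$-twisted. Hence
\begin{align}\label{eq:dim}
\dim\supp(\cQ|_y)\leq n\qquad\text{for every }y\in Y.
\end{align}

\subsection{A Lagrangian fibration on the partner}

\begin{lem}\label{lem:dominant}
Some component of $\supp\cQ$ dominates both $X^u$ and $Y$.
\end{lem}
\begin{proof}
Otherwise $\cQ$ vanishes on a product of dense Zariski open sets, the first of which we take over $U$. Let $c\in H^*(X^u\times Y,\bQ)$ be the direct image of $\ch(\cL)\ch(\cP)$. The vertical tangent bundle is trivial over $U$, so the index theorem for families shows that $c$ vanishes on this product. By the K\"unneth formula, $c$ is a sum of classes $x\otimes y$ in which $x$ or $y$ is supported on a proper subvariety. The forms $\bs_u^n$ and $\sigma_Y^n$ vanish on proper subvarieties. Therefore
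\begin{align*}
I=\int_{X^u\times Y}c\;\bs_u^n\,e^{-\omega^Y}\sigma_Y^n=0.
\end{align*}

On the other hand, \eqref{eq:type} shows that $\int_Y\ch(\cP)e^{-\omega^Y}\sigma_Y^n$ is a multiple of $e^{-\omega^X}\sigma_s^n$. The multiple is nonzero because the correspondence $\ch(\cP)$ is invertible. So $I$ is a nonzero multiple of
\begin{align*}
\int_{G^{s,u}}e^{c_1(\cL)-\omega^X}\sigma_s^n\,\bs_u^n.
\end{align*}
Let $b_i$ be local coordinates on $U$. On a fiber $A$, let $z_i$ be linear coordinates which are unitary for $\theta$. Along $A$, both $\sigma_s^n$ and $\sigma_u^n$ equal $a\,db_1\cdots db_n\,dz_1\cdots dz_n$, with the same $a\neq0$. Thus only the restriction of $c_1(\cL)-\omega^X$ to $A\times A$ contributes. With coordinates $z,w$ on the two factors, it is $\frac i2\sum(dz_j\,d\bar w_j+dw_j\,d\bar z_j)$. The integral over $A\times A$ is then $|a|^2$ times a nonzero constant which does not depend on the fiber. Hence $I\neq0$, a contradiction.
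\end{proof}

Let $\Sigma$ be any component as in the lemma. By \eqref{eq:dim}, its fibers $\Sigma_y$ have dimension at most $n$, and they cover $X^u$. So the meromorphic map $y\mapsto\Sigma_y$ to the Chow variety of $X^u$ has image of dimension at least $n$. Lemma \ref{lem:general} gives a Lagrangian fibration $\rho\colon Y\to B'$ with class proportional to $\psi(f)$, through which this map factors. Since $\rho$ is equidimensional over a normal base, $\Sigma$ is the preimage of a subvariety $\overline\Sigma\subset X^u\times B'$. All fibers of $\overline\Sigma\to B'$ have dimension at most $n$. In particular, $\overline\Sigma$ is generically finite over $X^u$.

\begin{lem}\label{lem:line}
For general $\xi$, the complex $\cQ|_\xi$ is a shift of a line bundle of degree zero on a smooth fiber of $\rho$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:general}, the components of $\supp\cQ$ which do not dominate $Y$ lie over a proper closed subset $\Delta\subset B'$. For general $\xi$, the support of $\cQ|_\xi$ is therefore the union of a subset of $\rho^{-1}(\Delta)$ and a nonempty finite set of smooth fibers outside $\Delta$. As $\cQ|_\xi$ is point-like, it is a single such fiber. The family $\cQ|_\xi$ is complete, and by \eqref{eq:dim} the members with a given support form a locus of dimension at most $n$. By \eqref{eq:normal}, the vector $v(\cQ|_\xi)$ is a nonzero multiple of $\psi(f)^n$. Now apply Lemma \ref{lem:point} with $r=0$.
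\end{proof}

\subsection{A second fibration on the dual}
By Lemma \ref{lem:line}, the variety $\overline\Sigma$ is unique and is the graph of a $K$-invariant rational map $X^u\dashrightarrow B'$. The assignment $\xi\mapsto\cQ|_\xi$ separates general $K$-orbits. So the general fiber of
\begin{align*}
g\colon X^u/K\dashrightarrow B'
\end{align*}
is irreducible and birational to $\Pic^0(Y_b)$, where $Y_b=\rho^{-1}(b)$.

Let $H$ be the movable divisor on $X^u/K$ obtained from a very ample divisor on $B'$. Following Amerik and Campana \cite{AC08}, we show that $H$ is not big. By (F3), the variety $X^u/K$ is $\bQ$-factorial and terminal, with trivial canonical class. On a resolution of $g$, the pullback of $H$ is the sum of a divisor from $B'$ and an effective exceptional divisor $E$. The canonical divisor is at least $\epsilon E$ for some $\epsilon>0$. If $H$ were big, $E$ would be big on the general fiber, and that fiber would be of general type.

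The pullback of $H$ to $X^u$ is thus movable and isotropic. By (F2), it comes from a Lagrangian fibration
\begin{align*}
\pi'\colon Z\to P=\bP^n
\end{align*}
on a birational model $Z$ of $X^u$. The group $K$ acts birationally on $Z$ and trivially on $H^2$, so it acts by automorphisms. The map $g$ factors through a birational map $P/K\dashrightarrow B'$.

\begin{lem}\label{lem:base}
The group $K$ acts trivially on $P$, and $P\dashrightarrow B'$ is an isomorphism.
\end{lem}
\begin{proof}
A prime divisor of $P$ is dominated by a divisor of $Z$, hence by one of $X^u$. The fibers of $\overline\Sigma\to B'$ have dimension at most $n$, so the image of this divisor in $B'$ has dimension at least $n-1$. Thus $P/K\dashrightarrow B'$ contracts no divisor. Both class groups have rank one, so this map is an isomorphism in codimension one.

If $K$ is nontrivial, it lies in the group $\Gamma$ of (F4) for $Z$. For $\Kum_n$ this holds because $K$ is generated by elements of order $n+1\geq3$. So $P\to P/K$ is \'etale outside a subset of codimension at least two. Since $\rho$ is equidimensional with connected fibers, this cover pulls back to a connected \'etale cover of the complement of such a subset in $Y$. As $Y$ is simply connected, $P=P/K$. Finally, an ample divisor on $B'$ corresponds to an ample divisor on $P$, so $P\cong B'$.
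\end{proof}

The variety $\Sigma$ is now bimeromorphic to the component of $Z\times_PY$ which dominates $P$. At its general point $\cQ$ has a single cohomology sheaf, of rank one. Choose a resolution of that component which is an isomorphism over the locus where $\pi'$ and $\rho$ are smooth. Transporting the sheaf to it and taking the double dual gives a twisted line bundle $\cN$.

For general $b\in P$, the restriction of $\cN$ to $Z_b\times Y_b$ defines the map $\xi\mapsto\cQ|_\xi$ from $Z_b$ to $\Pic^0(Y_b)$. This is an isogeny of degree $|K|$. Its dual is the map
\begin{align}\label{eq:dual}
Y_b\to\Pic(Z_b),\qquad y\mapsto\cN|_y,
\end{align}
which therefore has degree $|K|$ onto a component. The class of $\cN|_y$ is invariant under monodromy. By the invariant cycle theorem it is $k\theta$, where $k\in\bZ$ and $\theta$ is the primitive polarization of $Z_b$.

\subsection{End of the proof}
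\begin{proof}[Proof of Proposition \ref{prop:nonzero}]
Let $f'$ be the class of $\pi'$. Suppose that $\dv f'=1$. Then the group attached to $\pi'$ in (F3) has order $|K|$. Proposition \ref{prop:criterion}(b), applied to the direct image of $\cN$ on $Z\times Y$, shows that $Y$ is deformation equivalent to $Z$, hence to $X$. We always have $\dv f'=1$ for OG6 and OG10, by (F1). The same holds for $\Kum_n$ by (F3), since $K$ has an element of order $n+1$ and acts trivially on $P$.

It remains to treat the type $\Hilb$ with $\dv f'=m>1$. Here $K$ is trivial. The manifold $Z$ has Picard number two and a very general period. By Markman's classification \cite{Mar14}, it is bimeromorphic over $P$ to a twist of a moduli space $M=M_\Xi(0,mh,\chi)$ of sheaves on a K3 surface $\Xi$ with $\Pic\Xi=\bZ h$. We transport $\cN$ to this twist.

The smooth fibers of $M\to P=|mh|$ are the varieties $\Pic^dC$, where $C$ has genus $n$. Sums of translated theta divisors identify $\Pic^{k\theta}(\Pic^dC)$ with $\Pic^{k(n-1-d)}C$. So $\Pic^{k\theta}(M/P)$ is birational to a moduli space $M'=M_\Xi(0,mh,\chi')$, and we may assume $\chi'\neq0$.

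Recall that $R^i\pi_*\cO_M\cong\Omega^i_P$ for the fibration $\pi\colon M\to P$ \cite{Mat05}. So both the twist of $M$ and the gerbe on it are given by cocycles with values in $\Omega^1_P$, and both are trivial over the members $P_i$ of a Stein cover. There \eqref{eq:dual} defines bimeromorphic maps
\begin{align*}
g_i\colon Y|_{P_i}\dashrightarrow M'|_{P_i}.
\end{align*}
On overlaps they differ by the flows of a linear combination of the two cocycles. Since $H^1(P,\Omega^1_P)=\bC$, we can correct the $g_i$ by flows so that this cocycle is a multiple of $d\log(z_i/z_j)$. The pullbacks of the symplectic form of $M'$ then glue to a nonzero multiple of $\sigma_Y$. So the $g_i$ identify the vertical flows on the two sides up to one constant. Hence a twist of $Y$ is bimeromorphic to $M'$.

If $(0,mh,\chi')$ is primitive, then $M'$ is of type $\Hilb$ and we are done. Otherwise, by \cite{KLS06}, either $M'$ has a resolution of type OG10, or it is singular, locally factorial and terminal. The first case contradicts $b_2(Y)=23$. In the second case $M'$ is not birational to any hyperk\"ahler manifold, since birational $\bQ$-factorial terminal projective symplectic varieties are both smooth or both singular \cite{Nam06}.
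\end{proof}

\section{Proof of the main theorem}
We return to the original projective $X$ and $Y$, and treat kernels of rank zero. In one case we use that birational projective hyperk\"ahler manifolds are derived equivalent. This is proved in \cite{MSYZ25} for $\Hilb$ and in \cite[Theorem 1.2]{DWZ} for $\Kum_n$.

\begin{thm}\label{thm:main}
Let $X$ be a projective hyperk\"ahler manifold of type $\Kum_n$, $\mathrm{OG6}$, $\mathrm{OG10}$ or $\Hilb$. Then every smooth projective variety derived equivalent to $X$ is deformation equivalent to $X$.
\end{thm}
\begin{proof}
By \cite{HN11}, a partner $Y$ is hyperk\"ahler. By Proposition \ref{prop:nonzero}, we may assume $(\beta,\gamma)=0$. After scaling, either $\gamma=\beta$, or $\gamma=f+r\beta$ with $f\in\NS(X)$ primitive and isotropic. Accordingly, the $X_t$ run through all small deformations, or through those preserving $f$. In both cases $\omega^X_t$ is an arbitrary small class. We choose $X_t$ very general, and then $\omega^X_t$ as in Lemma \ref{lem:iso}. The complexes $E_y=\Phi_t^{-1}(\cO_y)$ are point-like and pairwise orthogonal, and they form a complete family.

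Suppose that $\gamma=\beta$. Then $E_y$ is supported at one point, so it is a shift of the structure sheaf of that point. We obtain an injective holomorphic map $Y_t\to X_t$, which is an isomorphism.

Suppose that $\gamma=f+r\beta$ and $\dv f=1$. By (F2), after a change of sign of $\gamma$, the class $f$ defines a Lagrangian fibration $X_t\to B$. By Lemma \ref{lem:iso}, each $E_y$ is supported on one fiber. This defines a map $\rho\colon Y_t\to B$, which is holomorphic because its graph is the image of $\supp\cP_t$. It is surjective because no $\Phi_t(\cO_x)$ vanishes. We have $v(E_y)\in\bC^*e^{rL}f^n$. By Lemma \ref{lem:point}, the general $E_y$ is a shift of a simple semihomogeneous bundle of slope $r\theta$. Proposition \ref{prop:criterion}(a) gives the result.

Suppose finally that $\dv f>1$, so that $X$ is of type $\Hilb$ or $\Kum_n$. We choose a different $t$ and reduce to nonzero rank. Let $N\subset\NS(X)_\bQ$ be spanned by an ample class and the $H^2$-components of $\gamma$ and $\varphi^{-1}(\alpha)$. If $t=[\sigma_{X_t}]$ with $\sigma_{X_t}\in N^\perp$, then both twists vanish, and $X_t$ and $Y_t$ are projective. So $\cP_t$ is an ordinary Fourier--Mukai kernel.

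Let $\delta\in H^2(X,\bZ)$ be a parallel transport of half the class of the Hilbert--Chow divisor. Since $\dim N\leq3$, Lemma \ref{lem:dense} gives such a $t$ at which a monodromy translate of $\delta$ is algebraic. By the Torelli theorem, $X_t$ is birational to a Hilbert scheme of points on a projective K3 surface, or to the generalized Kummer variety of an abelian surface $J$; see \cite{MM17}. By \cite{MSYZ25,DWZ}, we may replace $X$ by this variety and $Y$ by $Y_t$.

Now $X$ has an autoequivalence $\Theta$ with kernel of nonzero rank, obtained from the derived McKay correspondence \cite{BKR01,Hai01}. For the Hilbert scheme, use the $n$-th external power of the ideal sheaf of the diagonal of the surface. For the Kummer variety, put $J_0=\ker(J^{n+1}\to J)$. Use the Fourier conjugate of the tensor product with an $\mathfrak S_{n+1}$-linearized ample line bundle on the dual of $J_0$. In either case $\Theta$ sends $\bQ\beta$ to $\bQ e^\nu\alpha$ for some $\nu$.

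If the new $\Phi$ has nonzero rank, Proposition \ref{prop:nonzero} applies. Otherwise its vector $\gamma$ is $x+r\beta\neq0$ with $x\in\NS(X)_\bQ$, and
\begin{align*}
(e^{c_1(H)+\nu}\alpha,\gamma)=(c_1(H)+\nu,x)-r
\end{align*}
is nonzero for some line bundle $H$. Then $\Phi\circ(-\otimes H)\circ\Theta$ has nonzero rank, and Proposition \ref{prop:nonzero} applies to it.
\end{proof}

In particular, $X$ and $Y$ are diffeomorphic and have the same Beauville--Bogomolov lattice, Fujiki constant and Chern numbers. The theorem also determines the type of certain moduli spaces.

\begin{cor}
Let $X$ be as in Theorem \ref{thm:main}. Let $M$ be a connected smooth projective variety of the same dimension, with a flat family $(E_m)_{m\in M}$ of simple sheaves on $X$ such that $\Ext^*(E_m,E_{m'})=0$ for $m\neq m'$. Then $M$ is a hyperk\"ahler manifold of the same deformation type as $X$.
\end{cor}
\begin{proof}
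By the criterion of Bondal and Orlov, the family defines a fully faithful functor $D^b(M)\to D^b(X)$. It is an equivalence, since $X$ is connected with trivial canonical bundle \cite{Bri99}.
\end{proof}

\end{document}
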